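\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\usepackage[text={6.5in,9.0in},centering]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Norm}[1]{\left\|#1\right\|}
\newcommand{\wick}[1]{{:}#1{:}}
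\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Long-time estimates and exponential mixing\\
for the singular stochastic wave equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the damped wave equation on the two-dimensional torus with additive
space-time white noise and a Wick-ordered defocusing polynomial nonlinearity of
any degree, known as the hyperbolic $P(\Phi)_2$ model. For every initial state
that differs from a typical Gibbs sample by an element of
$H^{1-\eps}\times H^{-\eps}$, we prove moment bounds that are uniform in time
and exponential convergence in law to the Gibbs measure. The proof combines a
hitting-time argument with an entropy estimate
for the Galerkin approximations that is uniform in the dimension.
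\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of the damped \emph{stochastic wave
equation} on $\T^2=(\R/\mathbb Z)^2$:
\begin{equation}\label{E:SWE}
  \begin{dcases}
    \partial_t^2u+\partial_tu+(1-\Delta)u+\wick{f(u)}=\sqrt2\,\dot W, & t>0,\\
    (u,\partial_tu)(0)=\vec u_0.
  \end{dcases}
\end{equation}
Here $f=P'$ for a polynomial $P(x)=\sum_{j=0}^mc_jx^j$, and $W$ is a cylindrical
Wiener process on $L^2(\T^2)$, so that $\dot W$ is space-time white noise. The
solution is only a distribution, and the colons denote Wick renormalization. To
define it, let $\Lambda=(1-\Delta)^{1/2}$ and let $(e_j)$ be the real
trigonometric orthonormal basis, with $\Lambda e_j=\omega_je_j$. For an integer
$N\ge1$, let $\Pi_N$ be the projection onto
$E_N=\operatorname{span}\{e_j:\omega_j\le N\}$, and put
\[
  \sigma_N=\sum_{\omega_j\le N}\omega_j^{-2},\qquad
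  P_N(x)=\sum_{j=0}^mc_j\He_j(x;\sigma_N),\qquad f_N=P_N',
\]
where $\He_j(\cdot\,;\sigma)$ is the monic Hermite polynomial with variance
$\sigma$.

Write $\vec u=(u,\partial_tu)$, $\cH^s=H^s\times H^{s-1}$ and
$\cL=\partial_t^2+\partial_t+\Lambda^2$. The semigroup $S(t)$ of the equation
$\cL u=0$ has norm at most $\min(1,Ce^{-t/2})$ on every $\cH^s$. A \emph{mild
solution} of~\eqref{E:SWE} is an adapted process such that
\begin{equation}\label{E:Mild}
  \vec u(t)=S(t)\vec u_0-\int_0^tS(t-s)\big(0,\wick{f(u(s))}\big)\ud s
  +\sqrt2\int_0^tS(t-s)\big(0,\mathrm dW_s\big),
\end{equation}
where $\wick{f(u)}=\lim_Nf_N(\Pi_Nu)$ exists almost surely in
$L^1_{\rm loc}([0,\infty);H^{-\eps})$. The small number $\eps>0$ is fixed below.
\bigskip

The finite-dimensional model for~\eqref{E:SWE} is the kinetic Langevin equation
for $X=(q,p)\in E_N^2$,
\begin{equation}\label{E:Gal}
  \mathrm dq=p\ud t,\qquad
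  \mathrm dp=-\big(\nabla U_N(q)+p\big)\ud t+\sqrt2\,\Pi_N\mathrm dW,
\end{equation}
with $U_N(q)=\frac12\Norm{q}_{H^1}^2+V_N(q)$ and
$V_N(q)=\int_{\T^2}P_N(\Pi_Nq)$. Let $\gamma$ and $\gamma^0$ be the centered
Gaussian measures with covariances $\Lambda^{-2}$ and $I$, let
$\vec\gamma=\gamma\otimes\gamma^0$, and mark their images under $\Pi_N$ by a
subscript $N$. If $m$ is even and $c_m>0$, then~\eqref{E:Gal} has the invariant
law
\[
  \rho_N=\pi_N\otimes\gamma_N^0,\qquad \pi_N=Z_N^{-1}e^{-V_N}\gamma_N .
\]
As $N\to\infty$, $V_N$ has a limit $V$ in $L^2(\gamma)$, and $\rho_N$ converges
to the \emph{Gibbs measure}
\[
  \rho=\pi\otimes\gamma^0,\qquad \pi=Z^{-1}e^{-V}\gamma,
\]
whose first factor is the $P(\Phi)_2$ measure~\cite{Sim74}. For fixed $N$,
solutions of~\eqref{E:Gal} approach $\rho_N$ exponentially fast~\cite{MSH02},
but the constants in the classical proofs depend on $N$. Canonical stochastic
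quantization~\cite{RSS85} proposes to obtain $\rho$ as the long-time limit
of~\eqref{E:SWE} itself.

For the parabolic analogue of~\eqref{E:SWE}, Tsatsoulis and Weber~\cite{TW18}
proved exponential convergence from every initial state. Their proof uses the
dissipative effect of the nonlinearity and the strong Feller property, and the
wave equation has neither. Ergodicity for wave equations that need no
renormalization was obtained by Tolomeo~\cite{Tol20} and by Forlano and
Tolomeo~\cite{FT24}.

Much less is known in the singular case. Gubinelli, Koch and Oh~\cite{GKO18}
developed the local theory. Together with Tolomeo~\cite{GKOT22}, they constructed
the invariant dynamics for $\rho$-almost every initial state, and for the cubic
equation they proved a pathwise bound that grows double exponentially in time.
Tolomeo~\cite{Tol23} then showed that $\rho$ is ergodic, and that it is the only
invariant measure under which $\Norm{\wick{f(u)}}_{H^{-\eps}}$ is integrable.
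His state space consists of good data perturbed by arbitrary elements of
$\cH^{1-\eps}$. In~\cite[Section~1.1]{Tol23} he explains what blocks the usual
route to convergence from a given state: it needs a long-time estimate on a
single solution, and no such estimate was known for any singular wave equation.
Recently, Barashkov, Di Ges\`u and Laarne~\cite{BDL26} obtained rates of
convergence in $L^2(\rho)$ for the $\Phi^4_2$ and sine-Gordon models. Rates of
this kind apply to initial laws that have a density. They do not reach the
perturbed data just described, because the translate of $\rho$ by any
$\phi\notin\cH^1$ is singular with respect to $\rho$.

We prove the long-time estimate, together with exponential convergence, on a
state space of that form and for polynomials of every degree.

\begin{assumption}\label{A:P}
  The degree $m$ of $P$ is even, $m\ge4$ and $c_m>0$. Moreover,
  $0<\eps\le(12m^2)^{-3}$.
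\end{assumption}

Throughout the paper we set
\[
  k=m-1,\qquad \alpha=\frac1{6k},\qquad A=8m^3 .
\]
For $z\in\cH^{-\eps}$, let
$\vec\Psi(t)=S(t)z+\sqrt2\int_0^tS(t-s)(0,\mathrm dW_s)$ be the solution of the
linear equation. We compare laws on $\cH^{-\eps}$ in the Wasserstein distance
\[
  d(\mu,\nu)=\inf\big\{\E\big[1\wedge\Norm{X-Y}_{\cH^{-\eps}}\big]:
  X\sim\mu,\ Y\sim\nu\big\}.
\]
Our main result reads as follows.

\begin{theorem}\label{T:Main}
  Under Assumption~\ref{A:P}, there are a constant $c>0$ and a $\sigma$-compact
  set $\mathcal Y\subset\cH^{-\eps}$ with $\rho(\mathcal Y)=1$ that have the
  following properties. For every $z\in\mathcal Y$ and every
  $\phi\in\cH^{1-\eps}$, equation~\eqref{E:SWE} with $\vec u_0=z+\phi$ has a
  unique mild solution $\vec u=\vec\Psi+\vec v$ on $[0,\infty)$, and:
  \begin{enumerate}
    \item {\rm(Long-time estimates)} For every $\ell\ge1$,
      \[
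        \sup_{t\ge0}\E\Norm{\vec v(t)}_{\cH^{1-\alpha}}^\ell
        \le C_{z,\ell}\big(1+\Norm{\phi}_{\cH^{1-\eps}}\big)^{A\ell},
        \qquad
        \limsup_{t\to\infty}\E\Norm{\vec v(t)}_{\cH^{1-\alpha}}^\ell\le C_\ell .
      \]
      The same bounds hold for $\Norm{\vec u(t)}_{\cH^{-\eps}}$.
    \item {\rm(Exponential mixing)} For all $t\ge0$,
      \[
        d\big(\Law\vec u(t),\rho\big)
        \le C_z\big(1+\Norm{\phi}_{\cH^{1-\eps}}\big)e^{-ct}.
      \]
    \item {\rm(Time averages)} For every bounded Lipschitz function $\varphi$ on
      $\cH^{-\eps}$, almost surely
      $T^{-1}\int_0^T\varphi(\vec u(t))\ud t\to\int\varphi\ud\rho$ as
      $T\to\infty$.
  \end{enumerate}
  In particular, every invariant probability measure carried by
  $\mathcal X=\mathcal Y+\cH^{1-\eps}$ equals $\rho$.
\end{theorem}

Our choice of hitting levels comes from Chen, Foondun, Huang and
Salins~\cite{CFHS25}, who build on~\cite{Sal22}. To rule out explosion for a
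superlinear heat equation, they stop the solution at the time $\tau_n$ when its
norm reaches $3^n$ and attach an auxiliary equation to each level. An
exponential estimate for the stopped stochastic integral and the Borel--Cantelli
lemma show that level $n$ eventually takes a time at least $a_n$ to cross, where
$a_n$ is essentially the level divided by the drift. An Osgood condition gives
$\sum a_n=\infty$.

For~\eqref{E:SWE} the drift at level $3^n$ has size $3^{nk}$, so the Osgood
condition fails. Our auxiliary equation is different. At level $n$ we use the
system~\eqref{E:Gal}, with $N$ a power of $3^n$, and make it follow $u$ by a
very small feedback force. An exponential estimate then shows that $\tau_{n+1}$
is unlikely to be smaller than $3^{n/A}$. This is far more than non-explosion
requires, and we use the surplus: the auxiliary system reaches equilibrium in a
time of order $n$, long before it stops following $u$. That last assertion rests
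on our second theorem, in which $\Ent$ denotes relative entropy.

\begin{theorem}\label{T:Gal}
  Let $P$ be as in Assumption~\ref{A:P}. There are constants $C,c_*>0$,
  depending only on $P$, such that for every $N$ and every initial law $\mu_0$,
  the law $\mu_t$ of the solution of~\eqref{E:Gal} satisfies
  \[
    \Norm{\mu_t-\rho_N}_{\rm TV}\le Ce^{-c_*t}\big(1+\Ent(\mu_0|\rho_N)\big),
    \qquad t\ge0.
  \]
\end{theorem}

\begin{remark}
  Total variation cannot replace $d$ in Theorem~\ref{T:Main}. Let
  $D_N=\dim E_N$. For almost every $z$ we have
  $\Norm{\Pi_Nz}^2_{\cH^1}/D_N\to2$. For such $z$, the functionals
  $x\mapsto D_N^{-1}\langle\Pi_Nx,\Pi_NS(t)z\rangle_{\cH^1}$ tend to zero in
  $\rho$-probability. They also tend to zero in probability at $\vec v(t)$ and
  at the stochastic integral in~\eqref{E:Mild}, while at $S(t)z$ they eventually
  exceed $e^{-2t}$. Thus $\Law\vec u(t)$ and $\rho$ are mutually singular for
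  every $t$.
\end{remark}

\begin{remark}
  The uniqueness statement carries no integrability condition, and it contains
  that of~\cite{Tol23} for our range of $\eps$. Indeed, consider a stationary
  solution with $\E\Norm{\wick{f(u)}}_{H^{-\eps}}<\infty$. Sending the initial
  time in~\eqref{E:Mild} to $-\infty$ expresses $\vec u(0)$ as a sample of
  $\vec\gamma$ plus an element of $\cH^{1-\eps}$, so $\vec u(0)\in\mathcal X$.
  We make no claim about data outside $\mathcal X$. Also, our rates come from a
  compactness argument. They are not explicit, and we do not study their
  dependence on the size of the torus.
\end{remark}

Several other ingredients are borrowed. The use of Galerkin Gibbs measures for a
priori bounds goes back to Bourgain~\cite{Bou94}. Feedback on the low modes,
paid for by Girsanov's theorem, is the generalized coupling method; see
\cite{GMR17,KS20} and, for~\eqref{E:SWE}, \cite{Tol23}. The transport
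computation behind Theorem~\ref{T:Gal} is a kinetic version of those
in~\cite{OV00,Cor02}. For convex potentials, the idea of correcting the entropy
by the derivative of the Wasserstein distance is, to our knowledge, due to
Lu~\cite{Lu26}. Our potentials $U_N$ are not even uniformly semiconvex, and we
replace convexity by an averaged estimate in the style of Barashkov and
Gubinelli~\cite{BG20}.
\bigskip

Section~\ref{S:Prelim} collects the estimates that we need.
Theorem~\ref{T:Main} is proved in Section~\ref{S:Main} and Theorem~\ref{T:Gal}
in Section~\ref{S:Gal}. The latter proof uses only Lemmas~\ref{L:Wick}
and~\ref{L:Coercive} and the classical results recalled in
Appendix~\ref{S:App}.

\section{Some preliminaries}\label{S:Prelim}

We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner
product of $L^2(\T^2)$, and $\partial_i$ for the derivative in the direction
$e_i$. Further, $\Norm{g}_{W^{s,r}}=\Norm{\Lambda^sg}_{L^r}$ and
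$\Norm{Y}_\ell=(\E|Y|^\ell)^{1/\ell}$. Unless we say otherwise, constants may
depend on $P$ and $\eps$, but not on $N$, $n$, $t$, $z$ or $\phi$. We often use
Markov's inequality in the form
\begin{equation}\label{E:Markov}
  \Pro\big(|Y|>e\Norm{Y}_\ell\big)\le e^{-\ell}.
\end{equation}
It\^o's formula for powers of $U_N(q)+\frac12|p|^2$ shows that~\eqref{E:Gal}
does not explode, and that its solution has locally bounded moments of all
orders if the initial law has moments of all orders.

For a distribution $y$, let
$\Xi_N(y)=\big(\He_j(\Pi_Ny;\sigma_N)\big)_{0\le j\le m}$. For any family
$\Xi=(\Xi^j)_{0\le j\le m}$ of distributions, put
$|\Xi|_\kappa=\sum_j\Norm{\Xi^j}_{W^{-\kappa,2m}}$. The first lemma is standard.

\begin{lemma}\label{L:Wick}
  If $y\sim\gamma$, then $\Xi_N(y)$ has a limit $\Xi(y)$, and for
  $\kappa\in(0,1)$ and $\ell\ge1$,
  \begin{equation}\label{E:Wick}
    \big\||\Xi_N(y)|_\kappa\big\|_\ell
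    +N^{\kappa/2}\big\||\Xi(y)-\Xi_N(y)|_\kappa\big\|_\ell
    \le C_\kappa\ell^{m/2}.
  \end{equation}
  The bound on the first term also holds for $y\sim\pi_N$. Moreover,
  $|\log Z_N|\le C$ and
  \begin{equation}\label{E:Nelson}
    \big\|Z_N^{-1}e^{-V_N}-Z^{-1}e^{-V}\big\|_{L^1(\gamma)}\le CN^{-1/4}.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $n_1,\dots,n_j$ range over the dual lattice and write
  $\langle n\rangle=(1+|n|^2)^{1/2}$. For $N'>N$, the variance of
  $\Lambda^{-\kappa}(\Xi^j_{N'}-\Xi^j_N)$ at any point is at most
  \[
    j!\sum_{\max_i\langle n_i\rangle>N}
    \frac{\langle n_1+\dots+n_j\rangle^{-2\kappa}}{\prod_i\langle n_i\rangle^2}
    \le CN^{-\kappa}\sum
    \frac{\langle n_1+\dots+n_j\rangle^{-2\kappa}}
    {\langle n_1\rangle^{2-\kappa}\prod_{i\ge2}\langle n_i\rangle^2},
  \]
  and the last sum is finite by Young's convolution inequality. Gaussian
  hypercontractivity and Minkowski's inequality give~\eqref{E:Wick}. Nelson's
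  estimate~\cite[Chapter~V]{Sim74} states that
  $\sup_N\Norm{e^{-V_N}}_{L^r(\gamma)}<\infty$ for every $r<\infty$, and
  $Z_N\ge e^{-c_0}$ by Jensen's inequality. The remaining assertions follow from
  the Cauchy--Schwarz inequality, because
  $\Norm{V-V_N}_{L^2(\gamma)}\le CN^{-1/4}$ by~\eqref{E:Wick}.
\end{proof}

Define $F(\Xi,v)=\sum_{j=0}^kf^{(j)}(v)\,\Xi^j/j!$, which is linear in $\Xi$.
The binomial formula for Hermite polynomials gives
$f_N(\Pi_Ny+v)=F(\Xi_N(y),v)$.

\begin{lemma}\label{L:Product}
  For $0<\kappa\le\alpha$,
  \begin{align*}
    \Norm{F(\Xi,v)}_{H^{-\kappa}}
    &\le C_\kappa|\Xi|_\kappa\big(1+\Norm{v}_{H^{1-2\alpha}}\big)^k,\\
    \Norm{F(\Xi,v)-F(\Xi,w)}_{H^{-\kappa}}
    &\le C_\kappa|\Xi|_\kappa
    \big(1+\Norm{v}_{H^{1-2\alpha}}+\Norm{w}_{H^{1-2\alpha}}\big)^{k-1}
    \Norm{v-w}_{H^{1-2\alpha}}.
  \end{align*}
\end{lemma}

\begin{proof}
  The fractional Leibniz rule (see~\cite[Lemma~3.4]{GKO18}) implies that
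  \begin{equation}\label{E:Leibniz}
    \Norm{g_1g_2}_{W^{\kappa,r}}
    \le C\Norm{g_1}_{W^{\kappa,r_1}}\Norm{g_2}_{W^{\kappa,r_2}},
    \qquad \tfrac1{r_1}+\tfrac1{r_2}\le\tfrac1r,\quad 1<r,r_1,r_2<\infty.
  \end{equation}
  Taking $(r,r_1,r_2)=(4/3,4,2)$ and using duality, we get
  $\Norm{g\,\Xi^j}_{H^{-\kappa}}\le C|\Xi|_\kappa\Norm{g}_{W^{\kappa,4}}$. If $g$
  is a product of at most $k$ factors $g_i$, then
  $\Norm{g}_{W^{\kappa,4}}\le C\prod_i\Norm{g_i}_{W^{\kappa,4k}}$. Finally,
  $H^{1-2\alpha}\subset W^{\kappa,4k}$ because $2\alpha+\kappa\le1/(2k)$.
\end{proof}

The next lemma is our substitute for convexity. Put $\beta=1/(2m^2)$ and
$\cE(\xi)=\Norm{\xi}_{H^1}^2+\Norm{\xi}_{L^m}^m$.

\begin{lemma}\label{L:Coercive}
  Let $y$ and $\xi$ be $E_N$-valued random variables, not necessarily
  independent. Suppose that $y$ has law $\gamma_N$ or $\pi_N$ and that
  $\E\cE(\xi)<\infty$. Then, for every $\delta>0$ and every $i$ with
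  $\omega_i\le N$,
  \begin{gather}
    \sum_{j=1}^k\E\Big|\int_{\T^2}P_N^{(j)}(y)\,\xi^j\Big|
    \le\delta\,\E\cE(\xi)+C_\delta\big(1\wedge\E|\xi|^2\big)^{\beta/2},
    \label{E:Coercive}\\
    \Norm{\partial_iV_N(y+\xi)}_{4m/(4m-1)}\le C_i\big(1+\E\cE(\xi)\big).
    \label{E:UI}
  \end{gather}
\end{lemma}

\begin{proof}
  Define $r$ by $1/r=\beta+(1-2\beta)/m$, so that $k/r\le1-1/(2m)$.
  Interpolation gives
  $\Norm{\xi}_{W^{\beta,r}}\le C|\xi|^\beta\Norm{\xi}_{H^1}^\beta
  \Norm{\xi}_{L^m}^{1-2\beta}$. By H\"older's inequality,
  \[
    \theta\coloneqq\big\|\Norm{\xi}_{W^{\beta,r}}\big\|_r
    \le C\big(\E|\xi|^2\big)^{\beta/2}\big(\E\cE(\xi)\big)^{1/r-\beta/2}
    \le C\big(\E\cE(\xi)\big)^{1/r}.
  \]
  Each $P_N^{(j)}(y)$ is a fixed linear combination of the components of
  $\Xi_N(y)$. By duality and~\eqref{E:Leibniz}, the $j$th integral
  in~\eqref{E:Coercive} is bounded by
  $C|\Xi_N(y)|_\beta\Norm{\xi}_{W^{\beta,r}}^j$, whose expectation is at most
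  $C\theta^j$ by Lemma~\ref{L:Wick}. Use the first bound on $\theta$ if
  $\E|\xi|^2\le1$ and the second otherwise. Since $j<r$, Young's inequality
  yields~\eqref{E:Coercive}. In the same way,
  \[
    |\partial_iV_N(y+\xi)|
    =\Big|\sum_{j=0}^k\frac1{j!}\int_{\T^2}P_N^{(j+1)}(y)\,\xi^je_i\Big|
    \le C_i|\Xi_N(y)|_\beta\big(1+\Norm{\xi}_{W^{\beta,r}}\big)^k,
  \]
  and~\eqref{E:UI} follows from H\"older's inequality.
\end{proof}

As in~\cite{CFHS25}, the exponential estimate is applied to integrands that have
been made bounded by stopping. We need it in the following form.

\begin{lemma}[Exponential estimate]\label{L:Exp}
  Let $h$ be a progressively measurable $E_N$-valued process with
  $\int_0^\infty|h|^2\ud t\le M$ almost surely. There is a probability measure
  $\widetilde\Pro$, equal to $\Pro$ on $\mathcal F_0$, under which
  $W+\int_0^\cdot h\ud t$ is a cylindrical Wiener process, and
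  \[
    \Ent(\Pro|\widetilde\Pro)\le M/2,\qquad
    \Pro(B)\le e^{M/2}\,\widetilde\Pro(B)^{1/2}\quad\text{for every event $B$}.
  \]
\end{lemma}

\begin{proof}
  Let $\mathcal Z=\exp(-\int_0^\infty\langle h,\mathrm dW\rangle
  -\frac12\int_0^\infty|h|^2\ud t)$ and apply Girsanov's theorem to
  $\widetilde\Pro=\mathcal Z\Pro$. We have $-\E\log\mathcal Z\le M/2$ and
  $\E\mathcal Z^{-1}\le e^M$. By the Cauchy--Schwarz inequality,
  $\Pro(B)^2\le\E[\mathcal Z^{-1}]\,\E[\mathcal Z1_B]$.
\end{proof}

We now study~\eqref{E:Gal} with the rough initial states of
Theorem~\ref{T:Main}. We write $\Pro_z$ when $z$ is fixed, and
$\Pro_{\vec\gamma}$ when $z$ has law $\vec\gamma$ and is independent of $W$.
Under $\Pro_{\vec\gamma}$ the process $\vec\Psi$ is stationary,
so~\eqref{E:Wick} applies at each time to $\Xi_N(t)\coloneqq\Xi_N(\Psi(t))$ and
to its limit $\Xi(t)$.

\begin{proposition}\label{P:Rough}
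  For all large $L$ and all integers $N\in[L,L^{1/\eps}]$, there is a Borel set
  $\mathcal G_{L,N}$ with $\vec\gamma(\mathcal G_{L,N}^c)\le e^{-L}$ such that
  the following holds. If $z\in\mathcal G_{L,N}$ and
  $\Norm{\phi}_{\cH^{1-\eps}}\le L$, then the solution $X=(q,p)$
  of~\eqref{E:Gal} with $X_0=\Pi_N(z+\phi)$ satisfies
  \begin{gather}
    \Pro_z\Big(\int_0^L\Norm{f_N(q_t)}_{H^{-\alpha}}\ud t>L^A\Big)\le e^{-L},
    \label{E:Rough1}\\
    \Norm{\Law X_t-\rho_N}_{\rm TV}\le e^{-L}+N^Ae^{-c_*t},\qquad t\ge1.
    \label{E:Rough2}
  \end{gather}
\end{proposition}

\begin{proof}
  Put $t_0=L^{-4m}$ and $M=L^{14m}$.\medskip

  \noindent\textbf{Step I.} We first absorb $\phi$, and the nonlinearity on
  $[0,t_0]$, into the noise. Let
  $\Omega'=\{\int_0^1|\Xi_N(t)|_\eps^2\ud t\le L^{2m}\}$.
  By~\eqref{E:Wick} and~\eqref{E:Markov},
  $\Pro_{\vec\gamma}(\Omega'^c)\le e^{-10L}$. Write $q=\Pi_N\Psi+w$, so that
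  $\cL w=-\Pi_NF(\Xi_N,w)$ and $\vec w(0)=\Pi_N\phi$. On $\Omega'$, as long as
  $t\le t_0$ and $\Norm{\vec w}_{\cH^{1-\eps}}\le2L$, Lemma~\ref{L:Product}
  gives
  \begin{equation}\label{E:Short}
    \int_0^t\Norm{F(\Xi_N,w)}_{H^{-\eps}}^2\ud s\le CL^{4m-2},
    \qquad\text{hence}\qquad
    \int_0^t\Norm{F(\Xi_N,w)}_{H^{-\eps}}\ud s\le1 .
  \end{equation}
  By Duhamel's formula and continuity, these bounds persist up to $t_0$.

  Choose a smooth function $\zeta$ with $\zeta(0)=\zeta'(0)=\zeta'(t_0)=0$,
  $\zeta(t_0)=1$ and $|\zeta^{(i)}|\le Ct_0^{-i}$ for $i\le2$. Define
  \[
    \sqrt2\,h=\cL(\zeta w)
    =-\zeta\,\Pi_NF(\Xi_N,w)+2\zeta'\partial_tw+(\zeta''+\zeta')w,
  \]
  and switch $h$ off at time $t_0$, or earlier if $\int_0^t|h|^2\ud s$ reaches
  $M$. On $E_N$ we have
  $|\cdot|\le N^\eps\Norm{\cdot}_{H^{-\eps}}\le L\Norm{\cdot}_{H^{-\eps}}$.
  Therefore $\int_0^{t_0}|h|^2\ud t\le CL^2(L^{4m}+t_0^{-3}L^2)<M$ on $\Omega'$,
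  and there $h$ is not switched off early.

  Let $X'=(q',p')$ start from $\Pi_Nz$, solve
  $\cL q'=\sqrt2(\Pi_N\dot W+h)$ on $[0,t_0]$, and solve~\eqref{E:Gal}
  afterwards. On $\Omega'$ we have $q'=\Pi_N\Psi+\zeta w$ on $[0,t_0]$, and so
  \begin{equation}\label{E:Agree}
    X'_t=X_t\quad\text{for all $t\ge t_0$ on $\Omega'$}.
  \end{equation}

  \noindent\textbf{Step II.} To prove~\eqref{E:Rough1}, we work under
  $\Pro_{\vec\gamma}$ and let $\phi=\phi(z)$ be any measurable function of $z$
  with $\Norm{\phi}_{\cH^{1-\eps}}\le L$. Under the measure $\widetilde\Pro$ of
  Lemma~\ref{L:Exp}, the process $(X'_t)_{t\ge t_0}$ solves~\eqref{E:Gal} with
  initial law $\vec\gamma_N=Z_Ne^{V_N}\rho_N$. Let
  \[
    Y=\int_{t_0}^L\Norm{f_N(q'_t)}_{H^{-\alpha}}\ud t,\qquad B=\{Y>L^A-1\},
    \qquad \lambda=M^m.
  \]
  If the initial law were $\rho_N$, stationarity and Lemma~\ref{L:Wick} would
  give $\Norm{Y}_{2\lambda}\le CL\lambda^{m/2}=CL^{1+7m^3}$, and $B$ would have
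  probability at most $e^{-2\lambda}$. Also $\gamma(V_N>\lambda)\le e^{-3M}$,
  by~\eqref{E:Wick} and~\eqref{E:Markov}. Hence
  \[
    \widetilde\Pro(B)\le e^{-3M}+Z_Ne^{\lambda}e^{-2\lambda}\le2e^{-3M},
  \]
  and Lemma~\ref{L:Exp} gives $\Pro_{\vec\gamma}(B)\le2e^{-M}$.

  Denote the probability in~\eqref{E:Rough1} by $Q(z,\phi)$.
  By~\eqref{E:Short} and~\eqref{E:Agree}, we have shown that
  $\int Q(z,\phi(z))\,\vec\gamma(\mathrm dz)\le2e^{-10L}$. The function $Q$ is
  lower semicontinuous in $\phi$, so its supremum $Q^*(z)$ over the ball of
  radius $L$ is a supremum over a fixed countable set. We can thus choose
  $\phi(z)$ measurably with $Q(z,\phi(z))\ge Q^*(z)/2$, which gives
  $\int Q^*\ud\vec\gamma\le4e^{-10L}$. Set
  \[
    \mathcal G_{L,N}=\big\{z:\ Q^*(z)\le e^{-L},\ \Pro_z(\Omega'^c)\le e^{-L},\
    \Norm{z}_{\cH^{-1}}\le L\big\}.
  \]
  Markov's inequality and the Gaussian tail of $\Norm{z}_{\cH^{-1}}$ give
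  $\vec\gamma(\mathcal G_{L,N}^c)\le e^{-L}$.\medskip

  \noindent\textbf{Step III.} Fix $z\in\mathcal G_{L,N}$ and $\phi$. Let $\mu'$
  and $\mu''$ be the laws of $X'_{t_0}$ and $\Pi_N\vec\Psi(t_0)$ under $\Pro_z$.
  Lemma~\ref{L:Exp} gives $\Ent(\mu'|\mu'')\le M/2$.

  Under $\mu''$ the pairs $(\omega_jq_j,p_j)$ are independent and Gaussian. The
  covariance of one pair is $\Gamma\Gamma^*$, where $\Gamma:L^2(0,t_0)\to\R^2$
  sends a force $g$ to the state at time $t_0$ of the solution of
  $\cL y=\sqrt2\,g$ in that mode with zero data. If $y$ is the unforced solution
  whose state at time $t_0$ is $x$, then $g=2^{-1/2}\cL(\zeta y)$ satisfies
  $\Gamma g=x$ and $\Norm{g}_{L^2}\le Ct_0^{-2}|x|$. Hence
  $\Gamma\Gamma^*\ge ct_0^4I$, uniformly in $j$. Since
  $V_N(q)\le C(\sigma_N^{m/2}+\Norm{q}_{H^1}^m)$ and $\dim E_N\le CN^2$, it
  follows that
  \[
    \log\frac{\mathrm d\mu''}{\mathrm d\rho_N}(x)
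    \le CN^2\log L+C\big(1+\Norm{x}_{\cH^1}\big)^m .
  \]
  Moreover,
  $\Norm{X'_{t_0}}_{\cH^1}\le N^2\|\vec\Psi(t_0)\|_{\cH^{-1}}+\sqrt{2M}$.
  Therefore
  \[
    \Ent(\mu'|\rho_N)\le M/2+CN^2\log L+C\big(N^2L+\sqrt M\big)^m\le CN^{7m^2}.
  \]
  Theorem~\ref{T:Gal}, applied to $X'$ from time $t_0$, and~\eqref{E:Agree} now
  give~\eqref{E:Rough2}.
\end{proof}

\section{Proof of Theorem~\ref{T:Main}}\label{S:Main}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
  To the level $n$ we attach a height, a time, a feedback frequency and a
  Galerkin frequency:
  \[
    R_n=3^n,\qquad L_n=R_n^{1/A},\qquad K_n=R_n^{m/\alpha},\qquad
    N_n=K_n^{6/\alpha}.
  \]
  Then $N_n$ is an integer, and $N_n=L_n^{1728m^4k^2}\le L_n^{1/\eps}$ by
  Assumption~\ref{A:P}. We drop the index $n$ when it is fixed.\medskip

  \noindent\textbf{Step 1. The set $\mathcal Y$ and the hitting times.} Let
  \[
    \Omega_n=\Big\{\int_0^{L}|\Xi(t)|_\alpha\ud t\le R,\quad
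    \int_0^{L}|\Xi(t)-\Xi_{N}(t)|_\alpha\ud t\le RN^{-\alpha/2}\Big\}.
  \]
  By~\eqref{E:Wick} and~\eqref{E:Markov},
  $\Pro_{\vec\gamma}(\Omega_n^c)\le e^{-2L_n}$ for large $n$. Fubini's theorem,
  Lemma~\ref{L:Wick} and the Borel--Cantelli lemma show that
  $\vec\gamma$-almost every $z$ has the following properties:
  \begin{itemize}
    \item $z\in\cH^{-\eps/2}$;
    \item $\Pro_z$-almost surely, $|\Xi|_\eps\in L^2(0,T)$ and
      $|\Xi-\Xi_N|_\eps\to0$ in $L^2(0,T)$ as $N\to\infty$, for every $T$;
    \item there is $n_0(z)$ such that $z\in\mathcal G_{L_n,N_n}$ and
      $\Pro_z(\Omega_n^c)\le e^{-L_n}$ for all $n\ge n_0(z)$.
  \end{itemize}
  Let $\mathcal Y$ be a $\sigma$-compact set of such $z$ with
  $\vec\gamma(\mathcal Y)=1$. Then $\rho(\mathcal Y)=1$. We enlarge $n_0(z)$
  whenever an inequality below requires $n$ to exceed a constant.

  Fix $z\in\mathcal Y$ and $\phi\in\cH^{1-\eps}$, and write $\Pro=\Pro_z$. By
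  Lemma~\ref{L:Product}, equation~\eqref{E:Mild} is equivalent to
  \begin{equation}\label{E:v}
    \vec v(t)=S(t)\phi-\int_0^tS(t-s)\big(0,F(\Xi(s),v(s))\big)\ud s
  \end{equation}
  for a continuous $\cH^{1-\eps}$-valued process $\vec v$. The same lemma and
  the contraction principle give a unique maximal solution of~\eqref{E:v} that
  is continuous in $\cH^{1-\alpha}$. It is adapted, and it is continuous in
  $\cH^{1-\eps}$ by the case $\kappa=\eps$ of the lemma. Its lifetime is
  $\sup_n\tau_n$, where
  \[
    \tau_n=\inf\big\{t\ge0:\Norm{\vec v(t)}_{\cH^{1-\alpha}}\ge3^n\big\}.
  \]
  Let $n_*$ be the least $n\ge n_0(z)$ with
  $L_n\ge\Norm{\phi}_{\cH^{1-\eps}}$. Then
  \begin{equation}\label{E:nstar}
    L_{n_*}\le C_z\big(1+\Norm{\phi}_{\cH^{1-\eps}}\big).
  \end{equation}

  \noindent\textbf{Step 2. The auxiliary equation at level $n$.} Fix $n\ge n_*$
  and let $\Lambda_K=\max(\Lambda,K)$. Let $w$ solve the ordinary differential
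  equation in $E_N$
  \[
    \cL w+\Pi_NF(\Xi_N,w)=(\Lambda_K^2-\Lambda^2)\delta,\qquad
    \delta\coloneqq\Pi_Nv-w,\qquad \vec w(0)=\Pi_N\phi,
  \]
  up to the stopping time
  \[
    \varsigma=L\wedge\tau_{n+1}\wedge
    \inf\big\{t:\Norm{\delta(t)}_{H^{1-2\alpha}}\ge K^{-5/2}\big\}.
  \]
  The solution exists up to this time because $w$ stays bounded. Set
  $\sqrt2\,h=1_{[0,\varsigma)}(\Lambda_K^2-\Lambda^2)\delta$. Since
  $0\le\Lambda_K^2-\Lambda^2\le K^2$, we have
  \begin{equation}\label{E:Cost}
    \int_0^\infty|h|^2\ud t\le L/K\le R^{-2}\quad\text{almost surely}.
  \end{equation}
  Let $X=(q,p)$ solve~\eqref{E:Gal} with $X_0=\Pi_N(z+\phi)$ and with $W$
  replaced by $W+\int_0^\cdot h\ud t$. By uniqueness, $q=\Pi_N\Psi+w$ on
  $[0,\varsigma]$, and there $f_N(q)=F(\Xi_N,w)$. We estimate the error
  \[
    \cR=\int_0^\varsigma\Norm{F(\Xi,v)-f_N(q)}_{H^{-\alpha}}\ud t .
  \]
  The difference $\delta$ has zero initial data and solves
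  \[
    \partial_t^2\delta+\partial_t\delta+\Lambda_K^2\delta
    =-\Pi_N\big(F(\Xi,v)-f_N(q)\big).
  \]
  The energy inequality in $H^{-\alpha}$ gives
  $\Norm{\Lambda_K\delta}_{H^{-\alpha}}^2+\Norm{\partial_t\delta}_{H^{-\alpha}}^2
  \le\cR^2$ on $[0,\varsigma]$. Because $\Lambda_K\ge\Lambda$ and
  $\Lambda_K\ge K^\alpha\Lambda^{1-\alpha}$, this yields
  \begin{equation}\label{E:delta}
    \|\vec\delta\|_{\cH^{1-\alpha}}\le\cR,\qquad
    \Norm{\delta}_{H^{1-2\alpha}}\le K^{-\alpha}\cR .
  \end{equation}
  On $[0,\varsigma]$, the norms of $v$ and $w$ in $H^{1-2\alpha}$ are at most
  $4R$, and
  $\Norm{v-w}_{H^{1-2\alpha}}\le3RN^{-\alpha}+K^{-\alpha}\cR$. Split the
  integrand of $\cR$ as $F(\Xi,v)-F(\Xi,w)+F(\Xi-\Xi_N,w)$. On $\Omega_n$,
  Lemma~\ref{L:Product} gives
  \[
    \cR\le CR^k\big(RN^{-\alpha}+K^{-\alpha}\cR\big)+CR^{k+1}N^{-\alpha/2}
    \le CK^{\alpha-3}+CR^{-1}\cR .
  \]
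  The last term can be absorbed, so no Gronwall argument is needed, and
  $\cR\le K^{-5/2}$. By~\eqref{E:delta}, the third time in the definition of
  $\varsigma$ is then not attained. We conclude that
  \begin{equation}\label{E:Shadow}
    \varsigma=L\wedge\tau_{n+1}\quad\text{and}\quad
    \sup_{t\le\varsigma}\|\vec\delta(t)\|_{\cH^{1-\alpha}}\le\cR\le R^{-1}
    \qquad\text{on }\Omega_n.
  \end{equation}

  \noindent\textbf{Step 3. The hitting times are large.}\medskip

  \noindent\textbf{Claim:} For all $n\ge n_*$,
  \begin{equation}\label{E:Claim}
    \Pro\big(\Omega_n^c\cup\{\tau_{n+1}\le L_n\}\big)\le3e^{-L_n/2}.
  \end{equation}
  On $\Omega_n\cap\{\tau_{n+1}\le L\}$, restart~\eqref{E:v} at $\tau_n$ and
  write $\vec v(\tau_{n+1})=I_1+I_2+I_3$, where
  \begin{align*}
    I_1&=S(\tau_{n+1}-\tau_n)\vec v(\tau_n),\\
    I_2&=-\int_{\tau_n}^{\tau_{n+1}}S(\tau_{n+1}-s)
      \big(0,F(\Xi,v)-f_N(q)\big)\ud s,\\
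    I_3&=-\int_{\tau_n}^{\tau_{n+1}}S(\tau_{n+1}-s)\big(0,f_N(q)\big)\ud s .
  \end{align*}
  In $\cH^{1-\alpha}$, the sum has norm $3R$, the term $I_1$ has norm at most
  $R$, and $I_2$ has norm less than $R$ by~\eqref{E:Shadow}. So $I_3$ has norm
  greater than $R$, and the event
  $B=\{\int_0^L\Norm{f_N(q)}_{H^{-\alpha}}\ud t>L^A\}$ occurs. Under the measure
  $\widetilde\Pro$ of Lemma~\ref{L:Exp}, $X$ is an unforced solution
  of~\eqref{E:Gal}, so $\widetilde\Pro(B)\le e^{-L}$ by~\eqref{E:Rough1}. That
  lemma and~\eqref{E:Cost} give $\Pro(B)\le2e^{-L/2}$, which proves the claim.

  By the Borel--Cantelli lemma, almost surely $\tau_{n+1}>L_n$ for all large
  $n$. The solution is therefore defined for all times.\medskip

  \noindent\textbf{Step 4. Exponential mixing.} Given $t$, we work at the level
  $n=n(t)=\lfloor c't\rfloor$. Since $\log N_n$ is proportional to $n$, we can
  fix $c'\in(0,1)$ so small that
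  \[
    N_n^Ae^{-c_*t/2}\le3^{-n}\qquad\text{and}\qquad 3^ne^{-t/4}\le1 .
  \]
  Suppose that $n\ge n_*$. Then $2\le t\le(n+1)/c'\le L_n$.
  By~\eqref{E:Cost}, Lemma~\ref{L:Exp} and Pinsker's inequality,
  $\|\Pro-\widetilde\Pro\|_{\rm TV}\le3^{-n}$. Let $X^{\rm st}$ be a stationary
  solution of~\eqref{E:Gal}. Using~\eqref{E:Rough2} at time $t/2$ and the Markov
  property under $\widetilde\Pro$, we obtain
  \begin{equation}\label{E:Stat}
    \big\|\Law(X_s)_{s\ge t/2}-\Law(X^{\rm st}_s)_{s\ge t/2}\big\|_{\rm TV}
    \le C3^{-n}.
  \end{equation}
  Outside the event in~\eqref{E:Claim}, for $s\le t$,
  \[
    \vec u(s)-X_s=(I-\Pi_N)\vec\Psi(s)+(I-\Pi_N)\vec v(s)+\vec\delta(s).
  \]
  In $\cH^{-\eps}$, the last two terms are bounded by $3RN^{-1/2}$ and $R^{-1}$.
  The first has expected norm at most
  $N^{-\eps/2}(\Norm{z}_{\cH^{-\eps/2}}+C)$. Hence
  \begin{equation}\label{E:Close}
    \sup_{s\le t}\E\big[1\wedge\Norm{\vec u(s)-X_s}_{\cH^{-\eps}}\big]
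    \le C_ze^{-ct}.
  \end{equation}
  Comparing both $\rho_N$ and $\rho$ with $Z_N^{-1}e^{-V_N}\vec\gamma$ and
  using~\eqref{E:Nelson}, we also have $d(\rho_N,\rho)\le CN^{-\eps/2}$.
  Together with~\eqref{E:Stat} and~\eqref{E:Close}, this gives
  $d(\Law\vec u(t),\rho)\le C_ze^{-ct}$. If instead $n(t)<n_*$, then
  $d\le1\le L_{n_*}/L_{n(t)}$, and we use~\eqref{E:nstar}. This proves
  part~2.\medskip

  \noindent\textbf{Step 5. Long-time estimates.} Again let $n=n(t)\ge n_*$.
  Outside the event in~\eqref{E:Claim}, Duhamel's formula from time $t/2$
  and~\eqref{E:Shadow} give
  \[
    \Norm{\vec v(t)}_{\cH^{1-\alpha}}\le Ce^{-t/4}3^{n+1}+1
    +C\int_{t/2}^te^{-(t-s)/2}\Norm{f_N(q_s)}_{H^{-\alpha}}\ud s .
  \]
  The first term is bounded. For $X^{\rm st}$, the integral has $L^\ell$ norm at
  most $C\ell^{m/2}$ by Lemma~\ref{L:Wick}. Thus~\eqref{E:Markov}
  and~\eqref{E:Stat} show that, for all $\lambda>0$,
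  \begin{equation}\label{E:Tail}
    \Pro\big(\Norm{\vec v(t)}_{\cH^{1-\alpha}}>\lambda\big)
    \le C3^{-n(t)}+C\exp(-c\lambda^{2/m}).
  \end{equation}
  Now let $t\ge0$ be arbitrary and $\lambda\ge3^{n_*+1}$. Choose $j\ge n_*$ with
  $3^{j+1}\le\lambda<3^{j+2}$. If $t\le L_j$, we apply~\eqref{E:Claim} at level
  $j$. If $t>L_j$, then $n(t)\ge c'L_j-1\ge j$, and we apply~\eqref{E:Tail}.
  The two cases give
  \[
    \sup_{t\ge0}\Pro\big(\Norm{\vec v(t)}_{\cH^{1-\alpha}}>\lambda\big)
    \le C\exp(-c\lambda^{1/A}),\qquad\lambda\ge3^{n_*+1}.
  \]
  With~\eqref{E:nstar}, this proves the first bound in part~1. The second
  follows from~\eqref{E:Tail} and dominated convergence. The bounds for $\vec u$
  follow because $\vec\Psi(t)-S(t)z$ has bounded moments in $\cH^{-\eps}$ and
  $S(t)z\to0$.\medskip

  \noindent\textbf{Step 6. Time averages and uniqueness.} We may assume that
  $|\varphi|\le1/2$ and $\int\varphi\ud\rho=0$. Apply Theorem~\ref{T:Gal} to the
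  initial law $(1+\varphi-\int\varphi\ud\rho_N)\rho_N$. It shows that the
  covariances of $\varphi(X^{\rm st}_s)$ decay exponentially, uniformly in $N$.
  For $N=N_{n(t)}$ we also have $|\int\varphi\ud\rho_N|\le Ce^{-ct}$.
  By~\eqref{E:Stat} and~\eqref{E:Close},
  $\|\int_{t/2}^t\varphi(\vec u)\ud s\|_2\le C\sqrt t$ for all $t>0$, where $C$
  now depends on $z$, $\phi$ and $\varphi$. Summing over dyadic intervals gives
  $\|T^{-1}\int_0^T\varphi(\vec u)\ud s\|_2\le CT^{-1/2}$. The averages thus
  tend to zero almost surely along $T=j^2$, and hence along all $T$, since
  $\varphi$ is bounded.

  Finally, $\mathcal X$ is $\sigma$-compact in $\cH^{-\eps}$ and hence Borel. If
  $\nu$ is invariant and $\nu(\mathcal X)=1$, then part~2 and dominated
  convergence give $\int\varphi\ud\nu=\int\varphi\ud\rho$ for every bounded
  Lipschitz $\varphi$. So $\nu=\rho$.
\end{proof}

\section{Uniform relaxation---the proof of Theorem~\ref{T:Gal}}\label{S:Gal}

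For a law $\mu$ on $E_N^2$ with position marginal $\varrho$, put
$J(\mu)=\Ent(\mu|\varrho\otimes\gamma_N^0)$. The chain rule for entropy reads
\[
  \Ent(\mu|\rho_N)=\Ent(\varrho|\pi_N)+J(\mu).
\]
The noise dissipates only the second term directly, and the task is to control
the first. We write $\mathcal W$ for the quadratic Wasserstein distance on
$(E_N,|\cdot|)$.

\begin{proof}[Proof of Theorem~\ref{T:Gal}]
  In Steps 1--3 we assume that $\mu_0$ has finite entropy and moments of all
  orders. Let $\varrho_t$ be the law of $q_t$, and set
  \[
    J_t=J(\mu_t),\qquad\cD=\int_0^1J_t\ud t,\qquad
    \chi(t)=30t^2(1-t)^2,\qquad\bar\varrho=\int_0^1\chi(t)\varrho_t\ud t.
  \]
  Note that $\int_0^1\chi\ud t=1$ and $\chi+|\chi'|\le C\sqrt\chi$ on
  $[0,1]$.\medskip

  \noindent\textbf{Step 1. Dissipation.} The entropy $\Ent(\mu_t|\rho_N)$ is
  nonincreasing, and
  \begin{equation}\label{E:Diss}
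    \Ent(\mu_1|\rho_N)+2\cD\le\Ent(\mu_0|\rho_N).
  \end{equation}
  This standard inequality can be checked without any regularity of $\mu_t$.
  Alternate the Hamiltonian flow of $U_N(q)+\frac12|p|^2$ with the
  Ornstein--Uhlenbeck flow in $p$, each for a time $1/n$. The first preserves
  the entropy. The second preserves the position marginal and multiplies $J$ by
  at most $e^{-2/n}$, by Theorem~\ref{T:Gauss}. It therefore lowers the entropy
  by at least $2/n$ times the new value of $J$. The scheme converges in law to
  the solution of~\eqref{E:Gal}, since the drift is smooth and there is no
  explosion. Joint lower semicontinuity of relative entropy and Fatou's lemma
  give~\eqref{E:Diss}.\medskip

  \noindent\textbf{Step 2. A transport inequality.} We show that
  \begin{equation}\label{E:Transport}
    \int_0^1\chi(t)\Ent(\mu_t|\rho_N)\ud t
    \le C\cD+C\min\big(1,\sqrt\cD+\mathcal W(\bar\varrho,\pi_N)\big)^\beta .
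  \end{equation}

  \noindent\textbf{Step 2-1.} We first smooth the position. Let
  $G\sim\gamma_N^0$ be independent of the process, let $\eta\in(0,1)$, and put
  $x_t=q_t+\eta G$. Let $\varrho^\eta_t>0$ be the density of $x_t$, and define
  \[
    \bar p_t(x)=\E[p_t\,|\,x_t=x],\qquad
    \Theta_t(x)=\operatorname{Cov}(p_t\,|\,x_t=x),\qquad
    b_t(x)=\E[\nabla U_N(q_t)\,|\,x_t=x].
  \]
  These functions are built from Gaussian convolutions and are $C^1$ in $(t,x)$.
  It\^o's formula gives
  \[
    \partial_t\varrho^\eta+\dv(\varrho^\eta\bar p)=0,\qquad
    \partial_t(\varrho^\eta\bar p)
    +\dv\big(\varrho^\eta(\bar p\otimes\bar p+\Theta)\big)
    =-\varrho^\eta(\bar p+b).
  \]
  Hence
  \[
    a\coloneqq\partial_t\bar p+(\bar p\cdot\nabla)\bar p
    =-\bar p-b-\frac{\dv(\varrho^\eta\Theta)}{\varrho^\eta}.
  \]
  Differentiation of the Gaussian kernel shows that the last quotient equals
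  \[
    -\eta^{-1}\E\big[(p_t-\bar p_t(x))\langle p_t-\bar p_t(x),G\rangle
    \,\big|\,x_t=x\big].
  \]
  So $\bar p_t$ and $a_t$ are bounded in $L^4(\varrho_t^\eta)$ for $t\in[0,1]$,
  with bounds that may depend on $N$, $\mu_0$ and $\eta$.

  Let $D=\dim E_N$. Among laws with a given mean and covariance, the Gaussian
  has the least entropy relative to $\gamma_N^0$. Also, replacing $q_t$ by $x_t$
  does not increase $J$. Therefore
  \begin{equation}\label{E:J}
    \int\big(|\bar p_t|^2+\tr\Theta_t-D-\log\det\Theta_t\big)\varrho^\eta_t\ud x
    \le2J_t,
  \end{equation}
  and in particular $\int|\bar p_t|^2\varrho_t^\eta\ud x\le2J_t$.

  By Theorem~\ref{T:Flow}, there is a process $Y$ with
  $Y_t\sim\varrho_t^\eta$ and $\dot Y_t=\bar p_t(Y_t)$. Then
  $\ddot Y_t=a_t(Y_t)$, and $t\mapsto Y_t$ is of class $C^2$ in $L^2(\Omega)$.
  We have $\Norm{Y_t-Y_s}_2\le\sqrt{2\cD}$. Letting $\eta\to0$ and using the
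  convexity of $\mathcal W^2$, we get
  \begin{equation}\label{E:Slow}
    \mathcal W(\varrho_t,\bar\varrho)\le\sqrt{2\cD},\qquad 0\le t\le1.
  \end{equation}

  \noindent\textbf{Step 2-2.} Let $T_t$ be the Brenier map from
  $\varrho_t^\eta$ to $\pi_N$ (Theorem~\ref{T:Brenier}), and let
  \[
    w(t)=\tfrac12\mathcal W(\varrho_t^\eta,\pi_N)^2
    =\min_{y\sim\pi_N}\tfrac12\E|Y_t-y|^2 .
  \]
  This is an infimum of $C^2$ functions whose first two derivatives are
  uniformly bounded, so $w$ is Lipschitz and semiconcave. Fix a time $t$ at
  which $w$ is twice differentiable. Put $x=Y_t$, $y=T_t(x)$ and $\xi=x-y$, and
  evaluate all fields at $(t,x)$. The function $s\mapsto\frac12\E|Y_s-y|^2$
  touches $w$ from above at $t$. Thus $w'=\E\langle\xi,\bar p\rangle$ and
  $w''\le\E|\bar p|^2+\E\langle\xi,a\rangle$. In particular,
  \begin{equation}\label{E:wprime}
    |w'|\le2\sqrt{wJ_t}.
  \end{equation}

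  We integrate the divergence term of $a$ by parts, against a cutoff that is
  then removed. This is legitimate because $\xi$, $\Theta$ and
  $\dv(\varrho^\eta\Theta)/\varrho^\eta$ belong to $L^2(\varrho^\eta)$. The
  singular part of the derivative of $T_t$ is nonnegative, and dropping it gives
  \[
    w''+w'\le\E|\bar p|^2+\E\tr\big((I-\nabla T_t)\Theta\big)
    -\E\langle\xi,b\rangle .
  \]
  For positive definite matrices,
  $\tr(\nabla T_t\,\Theta)\ge D+\log\det\nabla T_t+\log\det\Theta$.
  By~\eqref{E:J},
  \[
    w''+w'\le2J_t-\E\log\det\nabla T_t-\E\langle\xi,\nabla U_N(x)\rangle+O(\eta).
  \]
  Here $O(\eta)$ accounts for $b-\nabla U_N$. It is uniform in $t$, although it
  depends on $N$ and $\mu_0$. The Monge--Amp\`ere equation gives
  \[
    \E\log\det\nabla T_t=\Ent(\varrho_t^\eta|\pi_N)+\E\big[U_N(y)-U_N(x)\big].
  \]
  We arrive at
  \begin{equation}\label{E:Second}
    w''+w'+\Ent(\varrho_t^\eta|\pi_N)+\E\mathcal B\le2J_t+O(\eta),
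  \end{equation}
  where $\mathcal B=U_N(y)-U_N(x)+\langle\nabla U_N(x),\xi\rangle$.\medskip

  \noindent\textbf{Step 2-3.} If $U_N$ were convex, $\mathcal B$ would be
  nonnegative. Instead, we expand $\mathcal B$ around $y$, whose law is known to
  be $\pi_N$:
  \[
    \mathcal B=\tfrac12\Norm{\xi}_{H^1}^2+kc_m\Norm{\xi}_{L^m}^m
    +\sum_{j=2}^k\frac{j-1}{j!}\int_{\T^2}P_N^{(j)}(y)\,\xi^j .
  \]
  Since $\E|\xi|^2=2w$, estimate~\eqref{E:Coercive} with a small $\delta$ gives
  \[
    \E\mathcal B\ge\tfrac12w-C(1\wedge w)^{\beta/2},
  \]
  with $C$ independent of $N$. Semiconcavity and~\eqref{E:wprime} give
  \[
    \int_0^1\chi\,(w''+w')\ud t\ge\int_0^1(\chi-\chi')w'\ud t
    \ge-\frac12\int_0^1\chi w\ud t-C\cD .
  \]
  Integrating~\eqref{E:Second} against $\chi$, we therefore obtain
  \[
    \int_0^1\chi\Ent(\varrho_t^\eta|\pi_N)\ud t
    \le C\cD+C\sup_{t\le1}\big(1\wedge w(t)\big)^{\beta/2}+O(\eta).
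  \]
  Let $\eta\to0$, use lower semicontinuity and~\eqref{E:Slow}, and add
  $\int_0^1\chi J_t\ud t\le C\cD$. This proves~\eqref{E:Transport}.\medskip

  \noindent\textbf{Step 3. Small dissipation forces small entropy.} We claim
  that there is $\delta_0>0$, independent of $N$ and $\mu_0$, such that
  \begin{equation}\label{E:Small}
    \cD\le\delta_0\quad\Longrightarrow\quad\Ent(\mu_1|\rho_N)\le\tfrac1{16}.
  \end{equation}
  Take any sequence of integers $N_n$ and initial laws with $\cD_n\to0$. The
  left side of~\eqref{E:Transport} is at least $\Ent(\mu_1|\rho_N)$, so it
  suffices to show that $\mathcal W(\bar\varrho_n,\pi_{N_n})\to0$ along a
  subsequence. We treat the case $N_n\to\infty$. If $N_n=N$ along a subsequence,
  the same argument applies within $E_N$, with $K=N$ below.\medskip

  \noindent\textbf{Step 3-1.} By~\eqref{E:Transport} and convexity,
  $\Ent(\bar\varrho_n|\pi_{N_n})\le C$. Let $\varrho$ be either $\bar\varrho_n$
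  or $\pi_{N_n}$, and let $N=N_n$. By Theorem~\ref{T:Gauss}, $\varrho$ is the
  law of $y+\xi$, where $y\sim\gamma_N$ and
  $\E\Norm{\xi}_{H^1}^2\le2\Ent(\varrho|\gamma_N)$. Taylor's formula
  and~\eqref{E:Coercive} give
  \begin{align*}
    \Ent(\varrho|\pi_N)&=\Ent(\varrho|\gamma_N)+\E V_N(y+\xi)+\log Z_N\\
    &\ge\Ent(\varrho|\gamma_N)+c_m\E\Norm{\xi}_{L^m}^m-\delta\,\E\cE(\xi)-C_\delta.
  \end{align*}
  For small $\delta$ this yields $\Ent(\varrho|\gamma_N)+\E\cE(\xi)\le C$. Using
  also~\eqref{E:UI} and $m\ge4$, we conclude that, uniformly in $n$,
  \begin{equation}\label{E:Compact}
    \Ent(\varrho|\gamma_N)\le C,\qquad
    \int\big(\langle q,e_i\rangle^4+|\partial_iU_N|^{4m/(4m-1)}\big)\ud\varrho
    \le C_i .
  \end{equation}
  Extend $\bar\varrho_n$ to all modes by independent Gaussian modes distributed
  as under $\gamma$. By the entropy bound, the densities of these extensions
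  with respect to $\gamma$ are uniformly integrable. Along a subsequence they
  converge weakly in $L^1(\gamma)$ to the density of a probability measure
  $\nu$.\medskip

  \noindent\textbf{Step 3-2.} We show that $\nu=\pi$. Fix $i$ and a $C^1_b$
  function $\varphi$ of finitely many modes of $q$. Write
  $p^i=\langle p,e_i\rangle$. For large $n$, It\^o's formula for
  $\chi(t)p^i_t\varphi(q_t)$ gives
  \[
    \int(\partial_i\varphi-\varphi\,\partial_iU_{N_n})\ud\bar\varrho_n
    =\int_0^1\Big((\chi-\chi')\,\E[p^i\varphi]
    -\chi\,\E\big[p^i\langle p,\nabla\varphi\rangle-\partial_i\varphi\big]\Big)
    \ud t .
  \]
  For fixed $q$, each expression $\psi$ in square brackets is a polynomial of
  degree at most two in $p$. Under $\gamma^0_{N_n}$ it has mean zero and
  variance at most $C_\varphi$. Thus
  $\log\int e^{\pm\lambda\psi}\ud\gamma^0_{N_n}\le C_\varphi\lambda^2$ for all
  small $\lambda>0$, uniformly in $q$ and $n$. The entropy inequality gives
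  $|\E\psi|\le J_t/\lambda+C_\varphi\lambda$. Since $\cD_n\to0$, the right side
  of the last display tends to zero.

  By Lemma~\ref{L:Wick}, $\partial_iU_{N_n}$ converges in $L^2(\gamma)$, and we
  denote the limit by $\partial_iU$. Truncating $\partial_iU_{N_n}$ and
  using~\eqref{E:Compact}, we may pass to the limit. We find that
  $\partial_iU\in L^1(\nu)$ and
  \begin{equation}\label{E:IBP}
    \int(\partial_i\varphi-\varphi\,\partial_iU)\ud\nu=0 .
  \end{equation}
  Fix $K$ and write $q=x+y$, with $x=\Pi_Kq$. For almost every $y$, the
  polynomials $x\mapsto V_N(x+y)$, of degree $m$, converge for almost every $x$.
  They therefore converge coefficientwise. So $V(\cdot+y)$ is a polynomial, and
  for $\omega_i\le K$ the function $\partial_iU$ is the $i$th partial derivative
  of $U_y(x)\coloneqq\frac12\Norm{x}_{H^1}^2+V(x+y)$. Take
  $\varphi=\varphi_1(x)\varphi_2(y)$ in~\eqref{E:IBP}. It follows that the
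  conditional Lebesgue density $g_y$ of $x$ under $\nu$ satisfies
  $\nabla(e^{U_y}g_y)=0$ in the sense of distributions. Hence
  $e^V\mathrm d\nu/\mathrm d\gamma$ does not depend on $x$. As $K$ is arbitrary,
  Kolmogorov's zero-one law shows that this function is constant. Thus
  $\nu=\pi$.\medskip

  \noindent\textbf{Step 3-3.} For fixed $K$, the marginals of $\bar\varrho_n$
  and $\pi_{N_n}$ on $E_K$ have the same weak limit, by Step 3-2
  and~\eqref{E:Nelson}. Their fourth moments are bounded, so their
  $\mathcal W$-distance tends to zero. Let $\varrho$ be either of the two
  measures, and let $\varrho^K$ be obtained from it by replacing the modes with
  $K<\omega_j\le N_n$ by independent Gaussian modes distributed as under
  $\gamma$. Theorem~\ref{T:Gauss}, applied conditionally on the low modes, gives
  \[
    \mathcal W(\varrho,\varrho^K)^2\le2K^{-2}\Ent(\varrho|\gamma_{N_n})
    \le CK^{-2}.
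  \]
  Therefore $\limsup_n\mathcal W(\bar\varrho_n,\pi_{N_n})\le C/K$ for every $K$.
  This proves~\eqref{E:Small}.\medskip

  \noindent\textbf{Step 4. Exponential decay.} Fix an integer $T>2/\delta_0$.
  Suppose that $\mu_0$ has compact support and $\Ent(\mu_0|\rho_N)\le3$.
  By~\eqref{E:Diss}, the integral of $J_t$ is at most $\delta_0$ over one of the
  intervals $[j-1,j]$ with $1\le j\le T$. So $\Ent(\mu_T|\rho_N)\le1/16$
  by~\eqref{E:Small}. Conditioning on large balls and using lower
  semicontinuity, we deduce that for every initial law,
  \begin{equation}\label{E:Sixteenth}
    \Ent(\mu_0|\rho_N)\le2\quad\Longrightarrow\quad
    \Ent(\mu_T|\rho_N)\le\tfrac1{16}.
  \end{equation}

  Linearity turns this into a contraction. Let $\mathcal T$ be the linear
  operator on $L^1(\rho_N)$ that sends the density of $\mu_0$ to that of
  $\mu_T$. Let $\Phi(x)=(1+|x|)\log(1+|x|)-|x|$, with Orlicz norm
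  $\Norm{g}_\Phi=\inf\{\lambda>0:\int\Phi(g/\lambda)\ud\rho_N\le1\}$. We use the
  elementary inequalities
  \[
    \Phi(4x)\le16\Phi(x),\qquad
    \Phi(x-1)\le x\log x-x+1\quad(x\ge0),\qquad
    \Norm{g}_{L^1}\le2\Norm{g}_\Phi .
  \]
  The last one follows from Jensen's inequality, since $\Phi(e-1)=1$.

  Let $\int g\ud\rho_N=0$ and $\Norm{g}_\Phi\le1$, and let $g_\pm$ be the
  positive and negative parts of $g$. Then
  $\psi_\pm=g_\pm+1-\frac12\Norm{g}_{L^1}$ are probability densities with
  $g=\psi_+-\psi_-$, and
  \[
    \int\psi_\pm\log\psi_\pm\ud\rho_N
    \le\int(1+g_\pm)\log(1+g_\pm)\ud\rho_N\le2 .
  \]
  By~\eqref{E:Sixteenth}, $\int\Phi(\mathcal T\psi_\pm-1)\ud\rho_N\le1/16$, so
  $\Norm{\mathcal T\psi_\pm-1}_\Phi\le1/4$. Hence
  $\Norm{\mathcal Tg}_\Phi\le1/2$, and $\mathcal T$ has norm at most $1/2$ on
  functions of mean zero.

  Finally, take $g=\mathrm d\mu_0/\mathrm d\rho_N-1$. By convexity,
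  $\Norm{g}_\Phi\le1+\Ent(\mu_0|\rho_N)$. Since the total variation distance to
  $\rho_N$ is nonincreasing,
  \[
    \Norm{\mu_t-\rho_N}_{\rm TV}
    \le\tfrac12\big\|\mathcal T^{\lfloor t/T\rfloor}g\big\|_{L^1}
    \le2^{-\lfloor t/T\rfloor}\big(1+\Ent(\mu_0|\rho_N)\big).
  \]
  As $T$ does not depend on $N$, the theorem follows.
\end{proof}

\appendix
\section{Appendix}\label{S:App}

Here are the three classical results used in Section~\ref{S:Gal}.

\begin{theorem}[Brenier and McCann; see {\cite[Theorems~2.12 and~4.8]{Vil03}}]
\label{T:Brenier}
  Let $\varrho$ and $\varrho'$ be positive probability densities on $\R^D$ with
  finite second moments. There is a convex function whose gradient $T$
  transports $\varrho$ to $\varrho'$ and is optimal for the quadratic cost. The
  distributional derivative of $T$ is a measure with values in the nonnegative
  symmetric matrices. Its absolutely continuous part $\nabla T$ satisfies
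  $\varrho=\varrho'(T)\det\nabla T$ almost everywhere.
\end{theorem}

\begin{theorem}[{\cite[Proposition~8.1.8]{AGS08}}]\label{T:Flow}
  Let $(\varrho_t)_{t\in[0,1]}$ be a weakly continuous family of probability
  measures on $\R^D$ with $\partial_t\varrho+\dv(\varrho\,b)=0$. Suppose that
  $b$ is $C^1$ and $\int_0^1\int|b_t|\ud\varrho_t\ud t<\infty$. If
  $Y_0\sim\varrho_0$, then the solution of $\dot Y_t=b_t(Y_t)$ exists on $[0,1]$
  almost surely, and $Y_t\sim\varrho_t$ for every $t$.
\end{theorem}

\begin{theorem}[Gross~\cite{Gro75} and Talagrand~\cite{Tal96}]\label{T:Gauss}
  Let $\mathcal N$ be the standard Gaussian measure on $\R^D$ and let $\mu$ be a
  probability measure. If $\mathrm dp=-p\ud t+\sqrt2\ud B$ with $p_0\sim\mu$,
  then $\Ent(\Law p_t|\mathcal N)\le e^{-2t}\Ent(\mu|\mathcal N)$. Moreover,
  there is a coupling of $x\sim\mu$ and $y\sim\mathcal N$ with
  $\E|x-y|^2\le2\Ent(\mu|\mathcal N)$.
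\end{theorem}

\end{document}
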